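\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand*{\chicf}{\chi_{\mathrm{cf}}}
\newcommand*{\chium}{\chi_{\mathrm{um}}}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\core}{core}

\begin{document}

\title{The tight bound between unique-maximum\\ and conflict-free colorings of graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A vertex coloring of a graph is conflict-free if every path uses some color exactly once. It is unique-maximum if every path uses its largest color exactly once. We prove that a graph with a conflict-free coloring with $k$ colors has a unique-maximum coloring with $O(k^2/\log k)$ colors. By a construction of Hodor and Micek, this is best possible up to the constant factor. On the way we show that such a graph has treewidth at most $56k$.
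\end{abstract}

\section{Introduction}

We compare two ways in which a vertex coloring can single out a vertex in each path of a graph.

\begin{definition}
A coloring $\varphi\colon V(G)\to\{1,\dots,k\}$ is \emph{unique-maximum} if, on every path of $G$, the largest color present is present only once. We write $\chium(G)$ for the least $k$ for which such a coloring exists.
\end{definition}

Such colorings are also called vertex rankings. The number $\chium(G)$ is the \emph{treedepth}, or \emph{centered chromatic number}, of $G$. The second notion ignores the order of the colors.

\begin{definition}
A coloring $\varphi\colon V(G)\to\{1,\dots,k\}$ is \emph{conflict-free} if, on every path of $G$, some color is present exactly once. We write $\chicf(G)$ for the least $k$ for which such a coloring exists.
\end{definition}

Recent papers call $\chicf(G)$ the \emph{linear chromatic number}. Clearly $\chicf(G)\le\chium(G)$. Let $f(k)$ be the largest value of $\chium(G)$ over all graphs with $\chicf(G)\le k$.

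Cheilaris and T\'oth \cite{CT} proved $f(k)\le 2^k-1$, gave graphs for which the ratio of the two numbers tends to $2$, and posed the problem of narrowing this gap. They also showed that $\chicf$ of a square grid is linear in its side. Kun, O'Brien, Pilipczuk, and Sullivan \cite{KOPS} proved a polynomial upper bound and conjectured that $f(k)\le 2k$. Results of Czerwi\'nski, Nadara, and Pilipczuk \cite{CNP} and of Bose et al.\ \cite{BDHJM} brought the bound down to $k^{10}(\log k)^{O(1)}$. That argument goes through the excluded grid theorem, and the recent preprint \cite{Haj} on this theorem would lower the exponent to $7$. Quadratic bounds were known for chordal graphs, circular-arc graphs, and proper minor-closed classes \cite{HKMR}.

In the other direction, Hodor and Micek \cite{HM} disproved the conjecture by showing that $f(k)\ge(\frac12-o(1))k^2/\log_2k$. We show that their lower bound has the right order.

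\begin{theorem}\label{thm:main}
There is a constant $c$ such that, for $k\ge2$, every graph with $\chicf(G)\le k$ satisfies $\chium(G)\le c\,k^2/\log_2 k$. Consequently $f(k)=\Theta(k^2/\log k)$.
\end{theorem}

The first step extends the linear lower bounds for grids \cite{CT} and pseudogrids \cite{BDHJM} to all graphs. Complete graphs show that it is tight up to the constant.

\begin{theorem}\label{thm:tw}
Every graph $G$ has treewidth at most $56\,\chicf(G)$.
\end{theorem}

We do not use grid minors. We select two edges at each color and pass a cycle through all of them. Discarding the colors that are hard to reach is an idea from \cite{KOPS,BDHJM}, and measuring progress by trees of bounded degree comes from \cite{CNP}. Other borrowed ideas are credited where they are used.

\paragraph{Paper organization.}
Section~\ref{sec:matroid} describes a matroid associated with a bramble. In section~\ref{sec:cycle} we find cycles through prescribed edges, and in section~\ref{sec:tw} we select the edges and prove theorem~\ref{thm:tw}. Sections~\ref{sec:clique} and~\ref{sec:few} combine many brambles, each too small for that theorem, into one cycle. Theorem~\ref{thm:main} is deduced in section~\ref{sec:general}, and section~\ref{sec:open} lists open problems.

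\subsection{Preliminaries}

We identify a vertex set with the subgraph it induces. We write $N(B)$ for the set of vertices outside $B$ with a neighbor in $B$, and $Y+u$ for $Y\cup\{u\}$. A \emph{linkage} is a set of disjoint paths, each with a designated first and last vertex. A tree is \emph{subcubic} if its maximum degree is at most $3$. The word \emph{independent} always refers to a matroid.

In a \emph{round} we delete at most one vertex from each component of a graph. It is standard that $\chium(G)$ is the least number of rounds in which all of $G$ can be deleted; this is the component game of \cite{CT}.

A \emph{bramble} is a family of connected vertex sets, any two of which intersect or are joined by an edge. Its \emph{order} is the least size of a set meeting all its members. Besides Menger's theorem, we use the following three results.

\begin{theorem}[\cite{ST}]\label{thm:ST}
A graph has treewidth at least $w-1$ if and only if it has a bramble of order at least $w$.
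\end{theorem}

\begin{theorem}[\cite{Per}]\label{thm:gammoid}
Let $Y$ be a set of vertices of a digraph. The sets of last vertices of the directed linkages starting in $Y$ are the independent sets of a matroid. The same holds for the sets of first vertices of the directed linkages ending in $Y$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 4]{KOPS}}]\label{thm:trees}
A tree $T$ of maximum degree at most $\Delta$, where $\Delta\ge3$, satisfies $\chium(T)\le(\log_2\Delta)\,\chicf(T)$.
\end{theorem}

\section{The matroid of a bramble}\label{sec:matroid}

In this section $G$ has a bramble of order $w\ge2\theta$, where $\theta$ is a positive integer. A vertex set is \emph{big} if it contains a member of the bramble. If $|Z|<w$, exactly one component of $G-Z$ is big, and we call it $\beta(Z)$. Since any two members touch,
\begin{equation}\label{eq:inside}
\text{if $B$ is big, then every connected big set avoiding $N(B)$ lies in $B$.}
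\end{equation}
Define
\[
\rho(Y)=\min\bigl(\theta,\ \min\{|N(B)| : B\text{ is big},\ B\cap Y=\emptyset\}\bigr).
\]
This is a version of the tangle matroid of Robertson and Seymour \cite{RS}. The way we use it is modeled on Diestel's proof of the path-width theorem \cite{Die}.

\begin{lemma}
The function $\rho$ is the rank function of a matroid. If $\rho(Y)<\theta$, then the set $B(Y)$ of vertices not spanned by $Y$ is big and connected, and $F(Y)=N(B(Y))$ is a basis of the span of $Y$.
\end{lemma}
\begin{proof}
Clearly $\rho$ is monotone, $\rho(\emptyset)=0$, and $\rho(\{u\})\le1$. Suppose that $B_1,B_2$ are big and have fewer than $\theta$ neighbors each. Some member avoids $N(B_1)\cup N(B_2)$, so $B_1\cap B_2$ is big by \eqref{eq:inside}. As $|N(\cdot)|$ is submodular, we get the submodular inequality for two sets of rank less than $\theta$. For other pairs it follows from monotonicity.

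Let $\rho(Y)<\theta$. The same argument shows that the sets attaining the minimum are closed under intersection. The smallest one, $B$, is connected, because its big component also attains the minimum. We have $\rho(Y+u)=\rho(Y)$ if and only if $u\notin B$. Hence $B=B(Y)$ and $|F(Y)|=\rho(Y)$. If a big set avoids $F(Y)$, then its big component lies in $B$ by \eqref{eq:inside}, and so has at least $\rho(Y)$ neighbors. Thus $F(Y)$ is independent.
\end{proof}

We call the sets $B(Y)$ \emph{regions}, and $N(B)$ the \emph{frontier} of a region $B$. A set $Y$ with $|Y|\le\theta$ is independent exactly when every big set avoiding it has at least $|Y|$ neighbors. This does not depend on $\theta$. A bramble of $G$ is also a bramble of any graph $G'\supseteq G$, so it defines a matroid there too.

\begin{lemma}\label{lem:region}
Let $B$ be a region with frontier $F$.
\begin{enumerate}
\item[(a)] If $Y\cap B=\emptyset$, there are $\rho(Y)$ disjoint $Y$--$F$ paths in $G-B$.
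\item[(b)] Let $Y$ be independent, with $F\subseteq Y\subseteq F\cup B$, and let $B'$ be a region disjoint from $Y$. Then there are $|Y|$ disjoint $Y$--$N(B')$ paths inside $(F\cup B)\setminus B'$.
\item[(c)] Let $G'\supseteq G$, let $\mathcal P$ be a linkage in $G'-B$ ending in $F$, and let $|Z|<\theta$. There is a connected big set $Q\subseteq B\setminus Z$ such that all but at most $|Z|$ paths of $\mathcal P$ avoid $Z$ and end at a neighbor of $Q$. Moreover, the first vertices of $\mathcal P$ are independent in $G'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Suppose that $Z$ separates $Y$ from $F$ in $G-B$. Add to $B$ all vertices reachable from $F\setminus Z$ in $G-B-Z$. The resulting set is big, avoids $Y$, and has all its neighbors in $Z$. So $|Z|\ge\rho(Y)$, and Menger's theorem applies.

(b) The complement of $B'$ is a flat containing $F$. So $B'\subseteq B$ and $N(B')\subseteq F\cup B$. The paths given by (a) meet $F$ at most in their first vertices. Hence they cannot leave $F\cup B$ and return.

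(c) Let $Q=\beta(F\cup(Z\cap B))\subseteq B$. Then $N(Q)\subseteq F\cup(Z\cap B)$, and $|N(Q)|\ge|F|$ because $F$ is independent. So at most $|Z\cap B|$ vertices of $F$ have no neighbor in $Q$. At most $|Z\setminus B|$ paths meet $Z$. For the last claim, let $Z$ be the neighborhood in $G'$ of a big set, and suppose that $|Z|<|\mathcal P|$. By \eqref{eq:inside} that set contains $Q$, and hence a whole path of $\mathcal P$.
\end{proof}

For $|Z|\le w-2$, let
\[
K(Z)=\{v : v\in\beta(Z+x)\text{ for every vertex }x\ne v\}.
\]
This set shrinks when $Z$ grows, and it grows when $G$ is replaced by a supergraph. A pair $e$ is \emph{free over} $S$ if $\rho(S\cup e)=\rho(S)+2$.

\begin{lemma}\label{lem:block}
\begin{enumerate}
\item[(a)] If $|Z|\le w-3$, then $K(Z)$ has a bramble of order at least $w-|Z|$.
\item[(b)] If $2\rho(S)+2\le\theta$, there is a set $Z$ with $|Z|\le2\rho(S)$ such that every vertex of $K(Z)$ is an end of an edge free over $S$.
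\end{enumerate}
\end{lemma}
\begin{proof}
(a) In the block tree of $\beta(Z)$, direct the edge between a cut vertex $x$ and a block $Q$ towards $Q$ if $Q-x\subseteq\beta(Z+x)$, and towards $x$ otherwise. Every cut vertex has an outgoing edge, so some block $Q$ is a sink. Then $Q\subseteq K(Z)$, and every member avoiding $Z$ meets $Q$. The intersections of these members with $Q$ are connected. They also touch, because two members that touch outside $Q$ share a cut vertex in $Q$. They form the required bramble.

(b) Let $F=F(S)$, and choose for each $z\in F$ a neighbor $z'\in B(S)$. Let $S'$ consist of $F$ and these neighbors, and let $Z=F(S')$. Take $u\in K(Z)\subseteq B(S')$, and suppose that no edge at $u$ is free over $S$. Then $F+u$ spans all neighbors of $u$, so $u\notin F(F+u)$.

Suppose that some $z\in F$ is not in $F(F+u)$. Then $z'$ is spanned by $F+u$ but not by $F$. By the exchange property $F+z'$ spans $u$, contrary to $u\in B(S')$. Hence $F(F+u)=F+x$ for some $x\ne u$, and $u\notin\beta(F+x)$. But $\beta(Z+x)\subseteq B(S')$ avoids $F+x$, so it lies in $\beta(F+x)$. This contradicts $u\in K(Z)$.
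\end{proof}

\section{Cycles through prescribed edges}\label{sec:cycle}

H\"aggkvist and Thomassen \cite{HT} showed that any $t$ disjoint edges of a $(t+1)$-connected graph lie on a cycle. We need an analogue that applies to sparse graphs.

\begin{theorem}\label{thm:cycle}
Let $G$ have a bramble of order at least $14n+2$, and let $T$ be an independent set of $n$ vertices. Let $M$ be a nonempty matching of new edges with ends in $T$. Then $G+M$ has a cycle that contains $M$ and avoids the vertices of $T$ not covered by $M$.
\end{theorem}

The proof uses P\'osa's rotations \cite{Pos}, in the spirit of Woodall's hopping argument \cite{Woo}. We join paths two at a time through a spare tree, and regrow the tree after each use. Put $\theta=7n+1$ and call the vertices of $T$ \emph{terminals}.

A \emph{system} is a linkage in $G+M$ that covers $M$, avoids the terminals not covered by $M$, and has an edge of $M$ on each path. If it has more than one path, we require each path to start with an edge of $M$. One path is \emph{active}, and its last vertex $v$ is the \emph{tip}.

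Fix a set $H$ disjoint from $T$ and from the system. Let $u$ denote a neighbor of $v$ in $G-H-T$. The following \emph{moves} are allowed.
\begin{enumerate}
\item If the last edge of the active path is not in $M$, delete $v$.
\item If $u$ is not on the system, append it to the active path.
\item If $u$ is on the active path and is not the predecessor of $v$, add $vu$ and delete the edge leaving $u$. The old successor of $u$ becomes the tip.
\item If $u$ is on another path, add $vu$ and delete the edge entering $u$. The old predecessor of $u$ becomes the tip, and its path becomes active.
\end{enumerate}
Moves preserve the number of paths, the set of first vertices, and the set of last vertices of inactive paths. Let $R$ be the set of vertices that some sequence of moves makes the tip.

\begin{lemma}\label{lem:rotate}
There is a set $Z$ with $|Z|<n$ such that $R$ is a union of components of $G-H-Z$ and contains $T\setminus Z$.
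\end{lemma}
\begin{proof}
Move 1 can be undone by move 2, so we may assume that the initial tip is a terminal $x_0$. Deleting $M$ from the initial system leaves paths, which we call \emph{segments}. Terminals occur only as ends of segments, the segment of $x_0$ is trivial, and ends that are not terminals are never in $R$. Note that a move deleting an edge makes one end of this edge the tip.

Let $u\notin R\cup T\cup H$ have a neighbor $v\in R$, and make $v$ the tip. As $u\notin R$, the vertex $u$ is on the current system, has been on it from the start, and is not the predecessor of $v$. So move 3 or 4 deletes an edge at $u$. The first edge ever deleted at $u$ is an edge $uu'$ of a segment, and $u'\in R$.

Let $I$ be the maximal subpath of this segment that starts at $u'$, leads away from $u$, and lies in $R$. We claim that $I$ ends in a terminal. Otherwise $I$ contains no terminal and is followed by a vertex $u''\notin R$. Take a shortest sequence of moves that makes a vertex of $I$ the tip. The path $uIu''$ is intact until the last move, which deletes one of its edges. Repeating move 1 then makes $u$ or $u''$ the tip, a contradiction.

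Thus $u$ is the first vertex outside $R$ on the segment that starts at some terminal of $R-x_0$. So there are fewer than $|R\cap T|$ such vertices $u$. Let $Z$ consist of them and of $T\setminus R$.
\end{proof}

\begin{definition}
A \emph{hub of strength} $q\le6n$ is a subcubic tree $H$ in $G-T$ with $\rho(T\cup H)=n+q$, such that there are $n$ disjoint paths from $T$ to $F=F(T\cup H)$ avoiding $H$ and $B=B(T\cup H)$.
\end{definition}

Delete $B$, forbid paths to enter $T\cup H$, and apply lemma~\ref{lem:region}(a) and theorem~\ref{thm:gammoid}. We obtain $n+q$ disjoint paths from $T\cup H$ to $F$ that meet $T\cup H$ only in their first vertices. Of these, $n$ start in $T$. The other $q$ are the \emph{rays} of the hub, and we let $Y$ be the set of their first vertices.

By lemma~\ref{lem:region}(c), $T\cup Y$ is independent. Every subtree $H'$ of $H$ is therefore a hub of strength at least $|Y\cap H'|$; cut each path from $T$ at its first vertex in $F(T\cup H')$.

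\begin{lemma}\label{lem:reach}
Let $H$ be a hub disjoint from a system. Among any $n$ rays there is one, with first vertex $y$, such that a sequence of moves makes the tip a neighbor $v$ of $y$. Here $v$ is the second vertex of the ray, or $v\in B$ if the ray is trivial.
\end{lemma}
\begin{proof}
Take $Z$ from lemma~\ref{lem:rotate} and $Q$ from lemma~\ref{lem:region}(c). Since $|Z|<n$, some path from $T$ avoids $Z$ and ends next to $Q$. It also avoids $H$, so $Q\subseteq R$. One of the $n$ rays also avoids $Z$ and ends next to $Q$. All its vertices except the first are then in $R$.
\end{proof}

\begin{lemma}\label{lem:grow}
Let $H$ be a hub of strength $q<6n$, disjoint from a system. Suppose that $q\ge2n$, or that $q\ge1$ and the system is $M$. Then some hub of strength $q+1$ is disjoint from a system with the same number of paths. In the second case this system is $M$.
\end{lemma}
\begin{proof}
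Replace $H$ by its smallest subtree containing $Y$. This does not change the span of $T\cup H$. All leaves are now in $Y$, so at least half of the rays start at vertices of degree at most $2$.

Suppose that $q\ge2n$. Apply lemma~\ref{lem:reach} to $n$ of these rays, remove $v$ from the system by move 1, and attach $v$ to $y$ as a new leaf of $H$. If $v\notin B$, the span is unchanged, and the ray is now shorter and starts at a leaf. So we can repeat this step until $v\in B$, when the rank goes up by one. The paths from $T$ extend to the new frontier by lemma~\ref{lem:region}(b), applied to $F+v$, and the extensions avoid $H$.

If the system is $M$, do the same along one such ray. No moves are needed.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:cycle}]
By lemma~\ref{lem:region}(a) and (b), any vertex of $B(T)$ is a hub of strength $1$. Starting from the system $M$, grow it to strength $6n$.

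Now let $H$ be a hub of strength $6n$, disjoint from a system. Some edge splits $H$ into subtrees $H_1,H_2$ that each contain at least $2n$ vertices of $Y$. Otherwise some vertex would have fewer than $2n$ of them in each of its at most three branches, which is impossible. By lemma~\ref{lem:reach} we can make the tip adjacent to $H_1$.

If there is another path, make it active and apply the lemma again. Two paths now end next to $H_1$, and we join them through $H_1$. The new system has fewer paths and avoids the hub $H_2$. By lemma~\ref{lem:grow} we return to strength $6n$, and repeat.

If there is only one path, reverse it and apply lemma~\ref{lem:reach} again. Both of its ends are then adjacent to $H_1$, and we close it into the required cycle.
\end{proof}

\section{Treewidth and conflict-free colorings}\label{sec:tw}

Consider a matroid and a finite set of \emph{demands}, each of which \emph{offers} a family of pairs of elements. A set $I$ of demands can be \emph{met} if we can choose a pair $e_i$ offered by each $i\in I$, so that the pairs are disjoint and their union is independent. The next proof adapts Haxell's alternating tree argument \cite{Hax}; see \cite{DRZ} for a related use with matroids.

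\begin{lemma}\label{lem:hall}
Let $I$ be a maximal set of demands that can be met. There is a set $J$ of demands, containing all those outside $I$, and a set $S$ with $|S|\le4|J\cap I|$, such that no pair offered by a demand of $J$ is free over $S$.
\end{lemma}
\begin{proof}
A \emph{run} consists of pairs $(e_i)_{i\in I}$ meeting $I$, with union $E$, further pairs $a_1,\dots,a_r$, and sets $\emptyset=D_0\subseteq\dots\subseteq D_r\subseteq E$. Let $J_t$ consist of the demands outside $I$ and those $i\in I$ for which $e_i$ meets $D_t$. For $1\le t\le r$ we require the following.
\begin{itemize}
\item The pair $a_t$ is offered by a demand of $J_{t-1}$.
\item The union $X_t=(E\setminus D_t)\cup a_1\cup\dots\cup a_t$ is disjoint and independent.
\item The set $D_t\setminus D_{t-1}$ has $b_t\le2$ elements and avoids $e_i$ for $i\in J_{t-1}\cap I$. Also $b_t>0$ if $t<r$.
\end{itemize}
Then $r\le|I|+1$. Choose a run with $(b_1,\dots,b_r,\infty)$ lexicographically least, and put $X_0=E$.

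Each $X_t$ spans $D_t\setminus D_{t-1}$. Otherwise we could remove an element from $D_t$ and stop the run at $t$. By induction, $X_t$ spans $E\cup a_1\cup\dots\cup a_t$.

Suppose that $r\ge1$ and $b_r=0$. Then $a_r$ is free over $E\cup a_1\cup\dots\cup a_{r-1}$. Let $i\in J_{r-1}$ offer $a_r$. By the maximality of $I$ we have $i\in I$, so let $t$ be the first index for which $e_i$ meets $D_t$. Replace $D_t$ by $D_t\setminus e_i$, replace $e_i$ by $a_r$, and stop at $t$. This is a run with the same $b_1,\dots,b_{t-1}$ and a smaller $b_t$, a contradiction.

So all $b_t$ are positive, and $r\le|J\cap I|$ for $J=J_r$. Let $S$ be the union of the $a_t$ and of the $e_i$ with $i\in J\cap I$. Suppose that a demand of $J$ offers a pair $a$ free over $S$. Then $(X_r\cap S)\cup a$ is independent and extends to a basis of $X_r\cup a$. In other words, $a$ can replace at most two elements of $X_r\setminus S$. This prolongs the run, again a contradiction.
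\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:tw}]
By theorem~\ref{thm:ST} it suffices to prove the following, by induction on $k$: if $G$ is colored with at most $k$ colors and has a bramble of order at least $56k+2$, then the coloring is not conflict-free. The case $k=0$ is vacuous.

Let $\theta=28k+1$. For each color used, make two demands, each offering all edges with an end of that color. Suppose first that all demands can be met. By theorem~\ref{thm:cycle}, with $n\le4k$, the chosen edges lie on a cycle. Deleting an edge of the cycle gives a path on which every color occurs at least twice.

Otherwise lemma~\ref{lem:hall} gives a nonempty set $J$, involving $j\ge1$ colors, and a set $S$ with $|S|\le8j$. By lemma~\ref{lem:block}(b), there is a set $Z$ with $|Z|\le16j$ such that $K(Z)$ avoids these $j$ colors. By lemma~\ref{lem:block}(a), $K(Z)$ has a bramble of order at least $56(k-j)+2$. We apply induction to it.
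\end{proof}

\begin{remark}
Hilaire et al.\ \cite{HKMR} proved $\chium(G)\le4.38\,(\tw(G)+1)\,\chicf(G)$. So theorem~\ref{thm:tw} already gives $f(k)\le250k^2$. The rest of the paper gains the factor $\log k$.
\end{remark}

\section{Replacing a region by a clique}\label{sec:clique}

Again $G$ has a bramble of order at least $2\theta$. Regions and frontiers are taken in $G$, although we consider paths in larger graphs.

\begin{lemma}\label{lem:transfer}
For $i=1,\dots,r$ let $G_i\supseteq G$ and $Y_i\subseteq V(G_i)$, with $\sum|Y_i|<\theta$. There is a region $B$, disjoint from all $Y_i$, whose frontier $F$ has at most $\sum|Y_i|$ vertices, with the following property. For every $i$ and every $X\subseteq V(G_i)\setminus B$, there are as many disjoint $Y_i$--$(F\cup X)$ paths in $G_i-B$ as there are disjoint $Y_i$--$(F\cup B\cup X)$ paths in $G_i$.
\end{lemma}
\begin{proof}
Given a region $B$ with frontier $F$, forbid paths in $G_i$ to leave a vertex of $F\cup B$. Consider the matroid of theorem~\ref{thm:gammoid} for linkages starting in $Y_i$. Let $a_i(B)$ be the rank of $F$ and $b_i(B)$ the rank of $F\cup B$, so $a_i\le b_i\le|Y_i|$. When we pass to a smaller region, $b_i$ does not increase. By lemma~\ref{lem:region}(b), $a_i$ does not decrease.

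Start with $B=B(\emptyset)$. If $a_i(B)<b_i(B)$, there is a linkage from $Y_i$ whose last vertices are $a_i(B)$ vertices of $F$ and one vertex $u\in B$. Pass to $B(F+u)$. The frontier grows by one, and $a_i$ increases by lemma~\ref{lem:region}(b). After at most $\sum|Y_i|$ steps we have $a_i=b_i$ for all $i$. Then $F$ spans $B$ in each of the matroids, which gives the stated property. It also gives $Y_i\cap B=\emptyset$, since a vertex of $Y_i\cap B$ would provide one more path.
\end{proof}

For $G'\supseteq G$, let $G'/B$ be obtained from $G'-B$ by adding a new \emph{virtual} edge between every two vertices of $F$.

\begin{corollary}\label{cor:transfer}
\begin{enumerate}
\item[(a)] Let $Y$ be independent in $G'\supseteq G$, with $|Y|<\theta$. Then for some region $B$ of $G$ there are $|Y|$ disjoint paths from $Y$ to $F$ in $G'-B$.
\item[(b)] Let $\mathcal P_1,\dots,\mathcal P_r$ be linkages in a supergraph of $G$, with $2\sum|\mathcal P_i|<\theta$. There is a region $B$ with $|F|\le2\sum|\mathcal P_i|$ such that each $(G\cup\mathcal P_i)/B$ contains a linkage with the same set of first vertices and the same set of last vertices as $\mathcal P_i$.
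\end{enumerate}
\end{corollary}
\begin{proof}
(a) Apply the lemma to $Y$, with $X=\emptyset$. If $|Z|<|Y|$, the big component of $G'-Z$ meets $Y$ by independence, and meets $B$ by lemma~\ref{lem:region}(c). So $G'$ has $|Y|$ disjoint paths from $Y$ to $B$.

(b) Let $Y_i$ and $Y_i'$ be the sets of first and last vertices of $\mathcal P_i$. Apply the lemma to all these sets, in the graphs $G\cup\mathcal P_i$. Suppose that $Z$ separates $Y_i$ from $Y_i'$ in $(G\cup\mathcal P_i)/B$. As $F$ is a clique, $Z$ also separates $F$ from one of them, say from $Y_i$. The lemma with $X=Y_i'$ gives $|\mathcal P_i|$ disjoint paths from $Y_i$ to $F\cup Y_i'$ that avoid $B$. Hence $|Z|\ge|\mathcal P_i|$, and Menger's theorem applies.
\end{proof}

\section{Families with few disjoint members}\label{sec:few}

Let $\mathcal F$ be a family of connected vertex sets of $G$. A set $U\subseteq V(G)$ is \emph{heavy} if it contains a member of $\mathcal F$. Let $\nu(U)$ be the largest number of disjoint members in $U$. The \emph{depth} $d(U)$ is the least number of rounds, played on $U$, after which no member is left intact. For a family of single vertices, this is essentially the rooted treedepth of \cite{HLMR}.

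Depth is monotone, the depth of a set is the largest depth of its components, and $d(U\setminus Z)\ge d(U)-|Z|$.

\begin{theorem}\label{thm:few}
Let $C=10^{12}$, let $k$ be sufficiently large, and let $h=\lfloor k^{1/10}\rfloor$. If $\chicf(G)\le k$ and $\nu(V(G))\le h$, then $d(V(G))<3Ck$.
\end{theorem}

Suppose that $d(V(G))\ge3Ck$, and fix a conflict-free coloring $\varphi$ with at most $k$ colors. We shall find a chain of disjoint subgraphs with brambles, each of which collects a share of the colors. One more subgraph, the root, collects the remaining colors and joins everything into a cycle on which no color is unique.

\subsection{A critical subgraph}

Let $\core(U)$ be the set of $v\in U$ such that, for every vertex $x\ne v$, the component of $U-x$ containing $v$ is heavy. It is monotone in $U$. Put $\lambda=k^{4/5}$ and choose $W\subseteq V(G)$ maximizing
\[
\Phi(W)=d(W)-C\,|\varphi(\core(W))|-\lambda\,\nu(W).
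\]
Then $d(W)\ge\Phi(V(G))\ge(2C-1)k$. From now on all sets lie in $W$. Write $\delta(U)=d(W)-d(U)$ and $\Gamma=\varphi(\core(W))$. A set \emph{misses} a color of $\Gamma$ if it contains no vertex of $\core(W)$ of that color. We have:
\begin{equation}\label{eq:thick}
\text{if $W-Z$ has two heavy components, then $|Z|\ge\lambda$.}
\end{equation}
Indeed, a deepest component $D$ of $W-Z$ has $\nu(D)<\nu(W)$, so $\Phi(D)\ge\Phi(W)-|Z|+\lambda$.

Let $d(U)\ge200k$. The \emph{scale} $s(U)$ is the least integer $s\ge0$ for which some $Z$ with $|Z|\le s$ leaves two components of $U-Z$ of depth at least $d(U)-s$. We say that such a set $Z$ \emph{splits} $U$.

For $|Z|<s=s(U)$, exactly one component $\beta_U(Z)$ of $U-Z$ has depth more than $d(U)-s$, and its depth is at least $d(U)-|Z|$. The sets $\beta_U(Z)$ with $|Z|<s/2$ are heavy, and any two intersect, because $\beta_U(Z\cup Z')\subseteq\beta_U(Z)\cap\beta_U(Z')$. So they form a bramble of order at least $s/2$, \emph{the bramble of $U$}. By theorems~\ref{thm:tw} and~\ref{thm:ST}, this argument also shows that $s(U)$ exists and is at most $114k$.

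We write $K_U(Z)$ for the set $K(Z)$ of this bramble in $U$. By \eqref{eq:thick}, $s(W)\ge\lambda$. The set $K_W(\emptyset)$ is nonempty by lemma~\ref{lem:block}(a), and it lies in $\core(W)$. Hence $\Gamma\ne\emptyset$.

\begin{lemma}\label{lem:miss}
If $|Z|+h+1<s(U)/2$, then $K_U(Z)$ misses at most $(\delta(U)+|Z|)/C$ colors.
\end{lemma}
\begin{proof}
Start with $Z'=Z$. As long as there is a vertex $x$ such that $\beta_U(Z')-x$ has a heavy component other than $\beta_U(Z'+x)$, add $x$ to $Z'$. Each step decreases $\nu(\beta_U(Z'))$, so we stop after $j\le h$ steps. Then $D=\beta_U(Z')$ satisfies
\[
\core(D)\subseteq K_U(Z)\cap\core(W),\qquad \delta(D)\le\delta(U)+|Z|+j,\qquad \nu(D)\le\nu(W)-j.
\]
The claim follows from $\Phi(D)\le\Phi(W)$.
\end{proof}

A \emph{border} of $A$ in $U$ is a vertex set meeting all edges between $A$ and $U\setminus A$.

\begin{lemma}\label{lem:split}
Let $d(U)\ge1000k$ and $s=s(U)>0$. There are disjoint sets $A,D\subseteq U$ of depth at least $d(U)-3s$, each with a border of size at most $2s$ in $U$, such that $s(A)\ge s/8$ and $\beta_A(Z)\subseteq\beta_U(Z)$ whenever $|Z|<s/8$.
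\end{lemma}
\begin{proof}
\textbf{Case 1:} \emph{for some $Z_0$ with $|Z_0|\le s/2$, the graph $U-Z_0$ has a component $D\ne\beta_U(Z_0)$ of depth at least $d(U)-3s$.}

Let $A=\beta_U(Z_0)$. Adding $Z_0$ to a set that splits $A$ shows that $s\le s(A)+s/2$. For $|Z|<s/8$, the set $\beta_A(Z)$ has depth more than $d(U)-s$, so it lies in $\beta_U(Z)$.

\smallskip
\noindent\textbf{Case 2:} \emph{there is no such $Z_0$.}

Let $Z_0$ split $U$, and let $D,D'$ be the two components. For $A\subseteq D'\cup Z_0$, let $\partial A$ be the set of vertices of $A$ with a neighbor in $U\setminus A$. Choose $A$ maximizing $d(A)-|\partial A|$. Comparison with $D'\cup Z_0$ shows that this value is at least $d(U)-2s$. In particular $|\partial A|\le2s$.

The graph $U-\partial A$ has a component inside $A$ of depth at least $d(U)-2s$, and another component containing $D$. As we are not in case 1, $|\partial A|>s/2$.

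Let $Z$ split $A$. One of the two components, $D''$, contains at most half of $\partial A$. Comparing $A$ with $D''\cup Z$ gives $2s(A)\ge|\partial A|/2$, so $s(A)>s/8$. Finally, for $|Z|<s/8$ the set $\beta_A(Z)$ has depth at least $d(U)-3s$. So it lies in $\beta_U(Z)$, again because we are not in case 1.
\end{proof}

\subsection{The root}

Apply lemma~\ref{lem:split} to $W$, obtaining $A$ and $D_1$. Apply it to $A$, obtaining the \emph{root} $A_0$ and $D_2$. Put $\sigma=s(A)\ge s(W)/8\ge\lambda/8$. The sets $A_0,D_1,D_2$ are disjoint and each has $\delta\le27\sigma$.

The bramble of $A_0$ has order at least $\sigma/16$. We call it the \emph{root bramble} and use it, with $\theta=\lfloor\sigma/32\rfloor$, in $A_0$ and in graphs containing $A_0$. For this bramble in the graph $W$,
\begin{equation}\label{eq:root}
K(Z)\text{ misses at most }26|Z|/C\text{ colors, whenever }|Z|\le\sigma/20 .
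\end{equation}
To see this, use the inclusions of lemma~\ref{lem:split} and then lemma~\ref{lem:miss}. If $|Z|+1<s(W)/8$, then $K(Z)=K_W(Z)$, which misses at most $|Z|/C$ colors. Otherwise $K(Z)\supseteq K_A(Z)$, which misses at most $(3s(W)+|Z|)/C\le26|Z|/C$ colors.

Next we identify the colors that cannot be collected inside the root. Among the sets $Z$ with $|Z|\le\sigma/20$, choose $Z^*$ maximizing
\[
100\cdot(\text{number of colors missed by }K_{A_0}(Z))-|Z|.
\]
Let $\Pi$ be the set of colors missed by $K_{A_0}(Z^*)$. By lemma~\ref{lem:miss}, $|\Pi|\le28\sigma/C$, and so $|Z^*|\le100|\Pi|\le\sigma/40$. Comparing $Z^*$ with $Z^*\cup Z$, we get:
\begin{equation}\label{eq:clean}
K_{A_0}(Z)\text{ misses at most }|Z|/100\text{ colors outside }\Pi\text{, whenever }|Z|\le\sigma/40 .
\end{equation}

A \emph{demand for a color} offers all non-virtual edges of the graph under consideration that have an end in $\core(W)$ of that color. Let $L=10^7$ and make $L$ demands for each color of $\Pi$. They can all be met in $W$, with respect to the root bramble. Otherwise lemmas~\ref{lem:hall} and~\ref{lem:block}(b) give a nonempty $J$ and a set $Z$, with $|Z|\le8|J|\le\sigma/20$, such that $K(Z)$ misses at least $|J|/L$ colors. This contradicts \eqref{eq:root}.

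Call the chosen edges \emph{reserved}. By corollary~\ref{cor:transfer}(a), there is a linkage $\mathcal P$ from their ends to the frontier of a region of $A_0$, avoiding that region. It has $2L|\Pi|\le\sigma/1000$ paths.

\subsection{The chain}

Let $p(D)$ be the number of vertices of $D$ that lie on $\mathcal P$ and have no successor in $D$ on their path. At most $p(D)$ paths meet $D$. If $D'\subseteq D$ has a border $Z$ in $D$, then $p(D')\le p(D)+|Z|$. If $D',D''$ are two components of $D-Z$, then $p(D')+p(D'')\le p(D)+|Z|$. The \emph{cost} of $D$ is $\delta(D)+p(D)$. The sets $D_1$ and $D_2$ have cost at most $\Delta_1=46\sigma$.

At stage $j$ we have two disjoint sets of cost at most $\Delta_j<Ck$; at stage $1$ these are $D_1$ and $D_2$. Replace each by a subset $D$ of minimum cost. Then
\[
p(D)\le3s(D),
\]
because splitting $D$ gives a component of cost at most $\delta(D)+s(D)+(p(D)+s(D))/2$.

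Let $A_j$ be the one of the two sets with the larger scale, let $s_j=s(A_j)$, and let $U_j$ be the union of the two sets. At most $6s_j$ paths of $\mathcal P$ meet $U_j$. Split the set other than $A_j$. This gives two sets of cost at most $\Delta_{j+1}=\Delta_j+2s_j$ for the next stage.

Stop when $\Delta_{m+1}\ge Ck$. The sets $A_j$ are disjoint and heavy, so this happens with $m\le h$. We have $U_1\supseteq\dots\supseteq U_m$, and these sets avoid the root. Call $j$ \emph{useful} if $s_j\ge\sqrt k$. For useful $j$ we use the bramble of $A_j$ with $\theta=\lfloor s_j/4\rfloor$.

A reserved edge \emph{reaches} $U_j$ if one of its two paths meets $U_j$. For each color of $\Pi$, \emph{keep} the $100$ reserved edges that reach the fewest sets $U_j$, together with their paths. The sets $U_j$ are nested. So, for every $j$, at most a fraction $100/L$ of the edges reaching $U_j$ are kept. Hence at most $1200s_j/L$ kept paths meet $U_j$.

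For each useful $j$ we also choose a set $Y_j\subseteq A_j$ of $100h$ vertices that is independent in two matroids: that of $A_j$, and that of the root bramble in $W$. This can be done greedily. Given a smaller such set $Y$, let $B'$ and $B''$ be the regions $B(Y)$ in the two matroids. By lemma~\ref{lem:region}(c), $B'\setminus N(B'')$ contains a connected heavy set. By \eqref{eq:thick} this set lies in $B''$, and we add one of its vertices to $Y$.

By corollary~\ref{cor:transfer}(a), there is a linkage $\mathcal L_j$ from $Y_j$ to the frontier of some region of $A_0$, avoiding that region.

\begin{lemma}\label{lem:torso}
For each useful $j$ there is a region $B_j$ of $A_j$ whose frontier $F_j$ satisfies $|F_j|\le\min(\sigma,s_j/1000)$, such that the following holds. Let $W^\sharp$ be obtained from $W$ by deleting all $B_j$ and adding virtual edges between all pairs in each $F_j$. For the root bramble in $W^\sharp$, the ends of the kept edges are independent, and $\rho(F_j)\ge50h$ for each useful $j$.
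\end{lemma}
\begin{proof}
Treat the useful indices in decreasing order. At index $j$, apply corollary~\ref{cor:transfer}(b) to $A_j$ and to the current versions of the following linkages: every $\mathcal L_i$, and the linkage $\mathcal P_j$ of kept paths that originally meet $U_j$. Replace each of them by the linkage obtained.

The new version of $\mathcal P_j$ uses only vertices of $U_j$ and of the original paths of $\mathcal P_j$. The other kept paths avoid $U_j$, so the kept paths still form a linkage. Moreover $|F_j|\le2(|\mathcal P_j|+100h^2)$, which gives the stated bound.

In the end all the linkages lie in $W^\sharp$ and still avoid their regions of $A_0$. By lemma~\ref{lem:region}(c), the ends of the kept edges are independent in $W^\sharp$, and so is each $Y_j$.

By lemma~\ref{lem:region}(a), there are $100h$ disjoint paths from $Y_j$ to $F_j$ in $A_j-B_j$. So a set $B$ that avoids $F_j$ and is big for the root bramble in $W^\sharp$ also avoids at least $100h-|N(B)|$ vertices of $Y_j$. As $Y_j$ is independent, $100h-|N(B)|\le|N(B)|$.
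\end{proof}

\subsection{Collecting the colors}

Make two new demands for each color of $\Gamma$. We first meet most of them in $A_m,\dots,A_1$, in this order. Let $u_j$ be the number of demands left after treating $A_j$. We claim that
\begin{equation}\label{eq:left}
u_j\le5\Delta_j/C+(m+1-j)\sqrt k .
\end{equation}
This holds for $u_{m+1}=2|\Gamma|\le2k$. If $j$ is not useful we do nothing, and \eqref{eq:left} follows from $10s_j/C\le\sqrt k$.

Let $j$ be useful. In the matroid of $A_j$ with $F_j$ contracted, take a maximal set $I$ of remaining demands that can be met. If $|I|\ge s_j/1000$, meet $\lceil s_j/1000\rceil$ of them. This number exceeds $10s_j/C$, so \eqref{eq:left} holds.

Otherwise meet all of $I$, and take $J$ and $S$ from lemma~\ref{lem:hall}. Lemma~\ref{lem:block}(b), applied to $F_j\cup S$, gives a set $Z$ with $|Z|\le\min(s_j/50,\,2\sigma+8|J|)$ such that $K_{A_j}(Z)$ misses all colors of $J$. By lemma~\ref{lem:miss},
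\[
|J|/2\le(\Delta_j+2\sigma+8|J|)/C .
\]
Hence $u_j\le|J|\le5\Delta_j/C$, and \eqref{eq:left} is proved. Note that the edges chosen in $A_j$ lie inside $B_j$.

To the $u_1$ demands that are left, add one demand for each useful $j$, offering the virtual edges of $F_j$. By \eqref{eq:left} there are at most $\sigma/1000$ demands in all.

\begin{lemma}\label{lem:rootmeet}
These demands can all be met in $W^\sharp$, with respect to the root bramble.
\end{lemma}
\begin{proof}
Otherwise lemma~\ref{lem:hall} gives a nonempty $J$ and a set $S$ with $|S|\le4|J|$. We bound the three kinds of demands in $J$.

\emph{Colors outside $\Pi$.} Take $Z$ from lemma~\ref{lem:block}(b) in $W^\sharp$, so $|Z|\le8|J|\le\sigma/40$. The set $K(Z)$ contains $K_{A_0}(Z)$, and no virtual edge has an end in $A_0$. So $K_{A_0}(Z)$ misses all colors of $J$. By \eqref{eq:clean}, there are at most $0.16|J|$ demands of this kind.

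\emph{Colors in $\Pi$.} Suppose that $b$ kept edges are not free over $S$. Their ends are independent, so $2b\le|S|+b$. Each color has $100$ kept edges, so there are at most $2|S|/100\le0.08|J|$ demands of this kind.

\emph{Virtual edges.} If $J$ contains the demand of $F_j$, then $50h\le\rho(F_j)\le|S|+1$, so $|J|\ge12h$. Hence there are at most $|J|/12$ demands of this kind.

The three bounds add up to less than $|J|$, a contradiction.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:few}]
By theorem~\ref{thm:cycle}, $W^\sharp$ has a cycle through all edges chosen in lemma~\ref{lem:rootmeet}. It uses a virtual edge of every $F_j$. We remove the virtual edges for one useful index $j$ at a time.

Delete from the cycle all virtual edges of $F_j$, and then all isolated vertices. What remains is a set of disjoint paths outside $B_j$, with ends in $F_j$. Represent each path by a new edge between its ends. Let $M$ consist of these edges and the edges chosen in $A_j$. Let $T$ consist of $F_j$ and the ends of the edges chosen in $A_j$, so $|T|\le s_j/100$.

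The members of the bramble of $A_j$ that lie in $B_j$ form a bramble of order at least $s_j/2-|F_j|$ in the graph $B_j\cup F_j$. The set $T$ is independent for this bramble, because a subset of $B_j$ has the same neighbors there as in $A_j$. Apply theorem~\ref{thm:cycle} in this graph, and put the paths back in place of the edges representing them. The new cycle has no virtual edge of $F_j$. It retains all other edges of the old cycle, and it contains the edges chosen in $A_j$.

We end with a cycle $O$ in $W$ that contains two vertices of $\core(W)$ of each color of $\Gamma$. For any vertex $x$, the graph $O-x$ is connected and contains a vertex of $\core(W)$, so it lies in a heavy component of $W-x$. Therefore $O\subseteq\core(W)$, and all colors on $O$ belong to $\Gamma$. Deleting an edge of $O$ gives a path with no unique color, a contradiction.
\end{proof}

\section{The two chromatic numbers of general graphs}\label{sec:general}

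Let $\mu(U)$ be the largest number of vertices of a tree of maximum degree at most $4$ contained in $U$. Let $\chicf(G)\le k$. By theorem~\ref{thm:trees}, such a tree in $G$ can be deleted in $2k$ rounds. Hence $\mu(G)\le4^{2k}$. We show that $O(k)$ rounds reduce $\mu$ by a power of $k$.

\begin{lemma}\label{lem:rooted}
Let $U$ be connected and $X\subseteq U$. If no subcubic tree in $U$ contains more than $t$ vertices of $X$, then all of $X$ can be deleted within $4t$ rounds.
\end{lemma}
\begin{proof}
We use induction on $t$, and may assume that $X\ne\emptyset$. Take a subcubic tree $S$ containing the largest possible number $n\le t$ of vertices of $X$, with all its leaves in $X$. Delete its vertices in $X$ and its vertices of degree $3$. This takes at most $2n$ rounds.

A remaining component that meets $S$ contains no vertex of $X$, since otherwise we could extend $S$. Consider a component that avoids $S$, and a subcubic tree $S'$ in it with $n'$ vertices of $X$. Join $S$ and $S'$ by a shortest path in $U$. At each end of this path where the degree becomes $4$, drop the old branch with the fewest vertices of $X$. The resulting tree is subcubic, so $\frac23(n+n')\le n$, that is, $n'\le n/2$. By induction, $2n$ more rounds suffice.
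\end{proof}

\begin{lemma}\label{lem:phase}
Let $k$ be sufficiently large, $t=\lfloor k^{1/10}/4\rfloor$, and $\chicf(G)\le k$. For every connected $U$ there is a sequence of at most $4t+3Ck$ rounds after which each remaining component $D$ satisfies $\mu(D)<4\mu(U)/t$.
\end{lemma}
\begin{proof}
Let $\mathcal F$ consist of the vertex sets of the trees in $U$ with maximum degree at most $4$ and at least $4\mu(U)/t$ vertices. Take a largest collection of disjoint such trees $T_1,\dots,T_r$. Choose one vertex in each, and call the set of chosen vertices $X$.

Suppose that a subcubic tree $S$ contains more than $t$ vertices of $X$. For each $T_i$ meeting $S$, assign every component of $T_i-S$ to a vertex of $S$ adjacent to it in $T_i$. A vertex of $S$ receives at most four components; attach the largest of them to it. We obtain a tree of maximum degree at most $4$, whose number of vertices is at least a quarter of the total size of these trees $T_i$. This is more than $\mu(U)$, a contradiction.

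By lemma~\ref{lem:rooted}, we can delete $X$ in $4t$ rounds. A remaining component $D$ has at most $4t$ neighbors in $U$, one for each round. Every $T_i$ that meets $D$ contains one of these neighbors, so $D$ meets at most $4t$ of the trees. Since the collection was largest possible, $\nu(D)\le4t\le h$. By theorem~\ref{thm:few}, another $3Ck$ rounds destroy all members of $\mathcal F$ in $D$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:main}]
For bounded $k$ we use $f(k)\le2^k-1$ from \cite{CT}. For large $k$, apply lemma~\ref{lem:phase} repeatedly, to all components at once. Initially $\mu\le4^{2k}$, and each application divides $\mu$ by at least $t/4=\Omega(k^{1/10})$. So no vertex is left after $O(k/\log k)$ applications, each of which takes $O(k)$ rounds. The matching lower bound on $f(k)$ is the theorem of Hodor and Micek \cite{HM}.
\end{proof}

\section{Discussion and open problems}\label{sec:open}

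Theorem~\ref{thm:main} determines the order of growth of $f$, but our constant is very large and we have not tried to optimize it. We do not know whether $f(k)\log_2k/k^2$ converges, or whether the constant $\frac12$ of \cite{HM} is optimal.

Likewise, the factor $56$ in theorem~\ref{thm:tw} is unlikely to be best possible. For the square grid, the bounds of \cite{CT} have better constants than ours, and the asymptotic values of both chromatic numbers of the grid remain unknown.

Finally, our proofs use several extremal choices and are not algorithmic. Suppose that we are given a coloring with $k$ colors of a graph whose treedepth is a large multiple of $k^2/\log k$. Can a path with no unique color be found in polynomial time?

\end{document}
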